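# Real and Deterministic Equiangular Tight Frames with the Restricted Isometry Property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Equiangular tight frames (ETFs) minimize worst-case coherence, which makes them natural candidates for the restricted isometry property (RIP). In dimension $M$, coherence only certifies sparsity levels of order $\sqrt M$, and many ETFs do no better. It has been open whether any real ETFs, or any explicit ETFs, break this square-root bottleneck. We answer both questions affirmatively. First, we prove that there are real ETFs of redundancy greater than 2 that are RIP at sparsity $M\exp(-C\sqrt{\log M})=M^{1-o(1)}$. This matches the exponent of random matrices, and it yields strongly regular graphs with a strong mixing property on small sets. Second, we give a deterministic polynomial-time construction of complex ETFs that are RIP at sparsity $M^{0.503}$. Both families come from twisting a Kronecker product by mutually unbiased bases.

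## 1 Overview

Compressed sensing seeks to recover a $K$-sparse vector $x$ from measurements $\Phi x$, where $\Phi$ is $M\times N$ with $M<N$. The standard sufficient condition is the following.

**Definition 1.** The *restricted isometry constant* $\delta_K$ of $\Phi$ is the least $\delta$ such that
$$(1-\delta)\|x\|^2\le\|\Phi x\|^2\le(1+\delta)\|x\|^2$$
for all $K$-sparse $x$. We call $\Phi$ *$(K,\delta)$-RIP* if $\delta_K\le\delta$.

If $\delta_{2K}<\sqrt2-1$, then $\ell_1$ minimization stably recovers every $K$-sparse vector [9]. Random matrices achieve this with $K$ nearly linear in $M$ [4]. For a matrix with unit-norm columns and worst-case coherence $\mu$, the Gershgorin estimate $\delta_K\le(K-1)\mu$ only reaches $K=O(\sqrt M)$ when $N\ge2M$.

That estimate is best for *equiangular tight frames*: matrices with orthogonal equal-norm rows, and with unit-norm columns whose pairwise inner products share a common modulus. In his thesis [18], Mixon shows that the Steiner ETFs of [12] have linearly dependent sets of $O(\sqrt M)$ columns. He then asks whether any ETF can rival random matrices as a restricted isometry, or whether optimal coherence rules out large sparsity levels. Chapter 3 of [18] (see also [2]) pursues this question for real ETFs, where it becomes a question about strongly regular graphs, and proposes the Paley ETF as a deterministic candidate. The question is raised again in [10].

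The Paley ETF breaks the bottleneck conditionally on a character sum conjecture [3], but the unconditional statement is open [1, Conjecture 29]. The explicit matrices known to break it are not ETFs. Those of Bourgain et al. [6] have coherence $M^{-1/2}$, and after several refinements they reach sparsity about $M^{1/2+8\cdot10^{-8}}$ (see [14, Table 1]). Kümmerle and Mixon [14] recently reached $M^{2/3-o(1)}$ by giving up low coherence: their matrices have $\mu\asymp M^{-1/3}$.

Our main result shows that optimal coherence costs nothing in the exponent, even over the reals.

**Theorem 2.** *For each $\alpha\in(0,\frac14)$ there is a constant $C$ with the following property. For every $N=4^r$ with $r\ge1$, there is a real $M\times N$ equiangular tight frame with $M=\frac12(N-\sqrt N)$ such that*
$$\delta_K\le e^{C\sqrt{\log N}}\Big(\frac KN\Big)^{\alpha}\qquad\text{for every }K.$$
*In particular, there are such frames that are $(K,\delta)$-RIP whenever $K\le\delta^5Ne^{-C'\sqrt{\log N}}$, where $C'$ is an absolute constant.*

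These frames have the same size and coherence as the $(2,2,2^r)$-Steiner ETFs, whose spark is at most $\sqrt N$. They are produced with probability $1-o(1)$ by a simple randomized procedure. Our second result uses no randomness.

**Theorem 3.** *There is an absolute constant $c>0$ with the following property. Let $p\equiv3\bmod4$ be a sufficiently large prime, let $R$ be the largest power of $4$ not exceeding $p^{0.33}$, and put $N=Rp^2$ and $M=\frac12(N-\sqrt N)$. A deterministic algorithm, running in time polynomial in $N$, constructs a complex $M\times N$ equiangular tight frame with $\delta_K\le N^{-c}$ for every $K\le N^{0.503}$.*

To our knowledge, these are the first real ETFs and the first explicit ETFs proved to break the square-root bottleneck. Both results have limits. The redundancy tends to 2, which is the redundancy of the Paley ETF, whereas it is unbounded in [6, 14]. The loss in Theorem 2 is more than polylogarithmic, and the exponent in Theorem 3 is well below the $2/3$ that [14] achieves without the ETF constraint. We do not settle the conjecture for the Paley ETF itself.

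Section 2 introduces the product behind both theorems. In Section 3, we iterate it with small random factors to prove Theorem 2. In Section 4, we apply it once with a large deterministic factor to prove Theorem 3. Throughout, $\log$ is the natural logarithm, and $\|\cdot\|$ is the Euclidean or spectral norm.

## 2 A product for equiangular tight frames

We work with the following normalization of the Gram matrix.

**Definition 4.** A *flat reflection* of order $N$ is a self-adjoint unitary $N\times N$ matrix whose entries all have modulus $N^{-1/2}$ and whose diagonal entries all equal $N^{-1/2}$. For a square matrix $U$ and a real number $k\ge0$, we let $\|U\|_{(k)}$ denote the largest spectral norm of a submatrix with at most $k$ rows and at most $k$ columns.

A real flat reflection is a rescaled symmetric Hadamard matrix with constant diagonal. Comparing with the Frobenius norm, every flat reflection satisfies
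$$\|U\|_{(k)}\le k/\sqrt N.\tag{1}$$

**Lemma 5.** *Let $U$ be a flat reflection of order $N\ge4$. Then $G=(I-U)/(1-N^{-1/2})$ is the Gram matrix of an $M\times N$ equiangular tight frame with $M=\frac12(N-\sqrt N)$ and $\delta_K\le4\|U\|_{(K)}$. If $U$ is real, the frame can be taken real.*

*Proof.* The eigenvalues of $U$ are $\pm1$ and its trace is $\sqrt N$. Hence $G$ is a positive multiple of an orthogonal projection of rank $M$. Its diagonal entries are 1 and its other entries have equal modulus, so it is the Gram matrix of an ETF. The bound on $\delta_K$ follows from $G-I=(N^{-1/2}I-U)/(1-N^{-1/2})$ and $N^{-1/2}\le\|U\|_{(K)}$. ∎

**Example 6.** The matrix $U_4=I_4-\frac12\mathbf 1\mathbf 1^{\mathrm T}$ is a real flat reflection, and so is each of its Kronecker powers. These powers do not break the bottleneck, since the $\sqrt N$-sparse vector $(1,-1,0,0)^{\otimes r}$ lies in the nullspace of the corresponding frame.

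To destroy such vectors, we use a different basis in each block of the Kronecker product.

**Lemma 7.** *Let $U$ be a flat reflection of order $R$, let $F$ be a self-adjoint unitary $b\times b$ matrix, and let $B_1,\dots,B_R$ be unitary $b\times b$ matrices. Suppose that*

(i) *every entry of every $B_i^*FB_j$ has modulus $b^{-1/2}$, and*

(ii) *every diagonal entry of every $B_i^*FB_i$ equals $b^{-1/2}$.*

*Put $B=B_1\oplus\cdots\oplus B_R$. Then $V=B^*(U\otimes F)B$ is a flat reflection of order $Rb$.*

*Proof.* The matrix $V$ is self-adjoint and unitary because $U\otimes F$ is. Its $(i,j)$ block is $U[i,j]\,B_i^*FB_j$, so (i) and (ii) give the required entries. ∎

Twisting Kronecker products by unbiased bases is not a new idea. McNulty and Weigert [17] use it to build complex Hadamard matrices, and Fickus and Mayo [11] use a related product to build ETFs. What we add is the analysis of restricted isometry.

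We view a vector $a$ of length $Rb$ as a list of *blocks* $a_1,\dots,a_R$ of length $b$. Multiplication by $B$ preserves the norm of each block, and tensoring a submatrix of $U$ with a unitary matrix preserves its spectral norm. Therefore,
$$|\langle a,Va'\rangle|\le\|U\|_{(k)}\|a\|\|a'\|\quad\text{if $a$ and $a'$ each have at most $k$ nonzero blocks.}\tag{2}$$
It remains to treat sparse vectors that are spread thinly over many blocks. This is where the choice of the $B_i$ matters.

## 3 Real equiangular tight frames with nearly linear sparsity levels

In this section, we choose the $B_i$ at random. We first describe their distribution. We then show that one application of Lemma 7 essentially preserves a bound of the form $\|U\|_{(k)}\le\Lambda(k/R)^\alpha$, and we iterate.

### 3.1 Random unbiased bases

Two $d\times d$ orthogonal matrices $P,Q$ are *unbiased* if all entries of $P^{\mathrm T}Q$ are $\pm d^{-1/2}$. When $d\ge4$ is a power of 4, there exist $d/2+1$ pairwise unbiased orthogonal matrices, obtained from Kerdock sets [7, 8]. Fix two disjoint collections $\mathcal P$ and $\mathcal Q$, each containing $d/4$ of them.

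Put $b=d^2$, and let $F$ be the swap $F(v\otimes w)=w\otimes v$ on $\mathbb R^d\otimes\mathbb R^d$. We take
$$B_i=P_i\otimes Q_i,\qquad P_i\in\mathcal P,\quad Q_i\in\mathcal Q,\tag{3}$$
with all $P_i$ and $Q_i$ independent and uniformly distributed. Then
$$(B_i^{\mathrm T}FB_j)[(x,x'),(y,y')]=(P_i^{\mathrm T}Q_j)[x,y']\cdot(Q_i^{\mathrm T}P_j)[x',y]=\pm\tfrac1d.$$
When $i=j$ and $(x,x')=(y,y')$, the two factors coincide, so the sign is positive. Thus the hypotheses of Lemma 7 hold for every outcome. This way of obtaining a constant diagonal is in the spirit of Goethals and Seidel [13].

The only other property we need is that a fixed vector tends to be spread out in the basis $B_i$.

**Lemma 8.** *For every $v\in\mathbb R^b$, we have $\mathbb E\|B_i^{\mathrm T}v\|_4^4\le25\|v\|^4/b$.*

*Proof.* First take a unit vector $u\in\mathbb R^d$. For $P\in\mathcal P$, consider the span of the matrices $\varphi\varphi^{\mathrm T}-I/d$, where $\varphi$ ranges over the columns of $P$. By unbiasedness, these spans are mutually orthogonal in the Frobenius inner product. The projection of $uu^{\mathrm T}$ onto the span for $P$ has squared norm $\|P^{\mathrm T}u\|_4^4-1/d$. Bessel's inequality therefore gives
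$$\mathbb E\|P^{\mathrm T}u\|_4^4\le\frac1{|\mathcal P|}+\frac1d=\frac5d,$$
and the same holds for $\mathcal Q$.

Now identify $v$ with a $d\times d$ matrix $W$ having columns $w_1,\dots,w_d$, so that $B_i^{\mathrm T}v$ becomes $P^{\mathrm T}WQ$. We apply the bound for $\mathcal Q$ to each row of $P^{\mathrm T}W$, and then use Minkowski's inequality:
$$\mathbb E\|P^{\mathrm T}WQ\|_4^4\le\frac5d\,\mathbb E\sum_x\Big(\sum_l(P^{\mathrm T}w_l)[x]^2\Big)^2\le\frac5d\Big(\sum_l\big(\mathbb E\|P^{\mathrm T}w_l\|_4^4\big)^{1/2}\Big)^2\le\frac{25}{d^2}\|v\|^4.\qquad∎$$

### 3.2 Restricted isometry of a random product

The following lemma is the heart of the paper. The product uses only $O(\log b)$ random bits per block, which is too few for a direct union bound over sparse vectors. However, $U$ has flat entries, so the images of sparse vectors under $U$ admit a much smaller net. We obtain this net by Maurey's empirical method, as Rudelson and Vershynin [19] do for random Fourier matrices.

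**Lemma 9.** *For each $\alpha\in(0,\frac14)$ there is $C_1\ge1$ with the following property. Let $U$ be a real flat reflection of order $R$ such that $\|U\|_{(k)}\le\Lambda(k/R)^\alpha$ for all $k\ge0$. Put $N=Rb$, and build $V$ by Lemma 7 from the random bases (3). Then with probability at least $1-\log_2(2b)/(4N)$,*
$$\|V\|_{(s)}\le C_1\big(\Lambda+b^2\sqrt{\log N}\big)\Big(\frac sN\Big)^\alpha\qquad\text{for all }s\ge0.$$

We will use the bounded differences inequality:

**Theorem 10** (McDiarmid [16]). *Let $\Psi$ be a real function of independent random variables, and suppose that changing the $i$th variable changes $\Psi$ by at most $c_i$. Then $\Pr[\Psi>\mathbb E\Psi+t]\le\exp(-2t^2/\sum_ic_i^2)$ for every $t>0$.*

*Proof of Lemma 9.* It suffices to consider integers $1\le s\le N$. If $s^3<N$, then (1) gives $\|V\|_{(s)}\le s/\sqrt N\le(s/N)^{1/4}$. So fix $s$ with $s^3\ge N$.

For $j=0,\dots,\log_2b$, put $k_j=\lfloor2^{j+2}s/b\rfloor\le4s$, and define two sets:

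- $\mathcal A_j$ consists of the vectors of norm at most 1 that have at most $k_j$ nonzero blocks, where each block has at most $2^{-j}b$ nonzero entries and norm at most $\sqrt{b/s}$.
- $\mathcal Z_j$ consists of the vectors $(U\otimes I_b)w$, where $\|w\|\le1$ and $w$ has at most $k_j$ nonzero blocks.

Neither set depends on $B$. Put
$$\Psi_j(z)=\sup_{a\in\mathcal A_j}\langle Ba,z\rangle.$$

**Step 1: Reduction to $\Psi_j$.** Let $a$ be an $s$-sparse unit vector. Let $a^{(-1)}$ consist of its blocks of norm greater than $\sqrt{b/s}$. There are fewer than $s/b$ of these. For $j\ge0$, let $a^{(j)}$ consist of those remaining blocks whose number of nonzero entries lies in $(2^{-j-1}b,\,2^{-j}b]$. There are fewer than $2^{j+1}s/b$ of these. Then $a$ is the sum of these pieces, $a^{(j)}\in\mathcal A_j$ for $j\geq0$, and
$$a^{(\le j)}:=a^{(-1)}+\cdots+a^{(j)}$$
has at most $k_j$ nonzero blocks.

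Decompose a second $s$-sparse unit vector $a'$ in the same way. Since $V$ is symmetric,
$$\langle a,Va'\rangle=\langle a^{(-1)},Va'^{(-1)}\rangle+\sum_{j\ge0}\Big(\langle a^{(j)},Va'^{(\le j)}\rangle+\langle a'^{(j)},Va^{(\le j-1)}\rangle\Big).$$
By (2), the first term is at most $\|U\|_{(s/b)}\le\Lambda(s/N)^\alpha$. For the other terms, write $V=B^{\mathrm T}(U\otimes I_b)(I_R\otimes F)B$, and note that $(I_R\otimes F)B$ preserves the norm of each block. It follows that
$$\|V\|_{(s)}\le\Lambda\Big(\frac sN\Big)^\alpha+2\sum_{j=0}^{\log_2b}\ \sup_{z\in\mathcal Z_j}\Psi_j(z).\tag{4}$$
Terms with $k_j=0$ vanish, so from now on we fix $j$ with $k:=k_j\ge1$.

**Step 2: The mean.** Fix $z\in\mathcal Z_j$, and relabel the blocks so that $\|z_1\|\ge\|z_2\|\ge\cdots$. For each $i\ge k$, the first $i$ blocks of $z$ are obtained from $w$ through a submatrix of $U$ with at most $i$ rows and columns. Hence
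$$\sum_{l\le i}\|z_l\|^2\le\Lambda^2(i/R)^{2\alpha}\qquad(i\ge k).\tag{5}$$
In particular, $\|z_i\|^2\le\Lambda^2(i/R)^{2\alpha}/i$. Since $4\alpha<1$, comparison with an integral gives
$$\sum_{i>k}\|z_i\|^4\le\frac{\Lambda^4}{R^{4\alpha}}\sum_{i>k}i^{4\alpha-2}\le\frac{\Lambda^4}{(1-4\alpha)k}\Big(\frac kR\Big)^{4\alpha}.\tag{6}$$

Put $Y_i=\|B_i^{\mathrm T}z_i\|_4$. Each block of $a\in\mathcal A_j$ satisfies $\|a_i\|_{4/3}\le(2^{-j}b)^{1/4}\|a_i\|$, and at most $k$ blocks are nonzero. Hölder's inequality therefore gives
$$\langle Ba,z\rangle\le(2^{-j}b)^{1/4}\sum_i\|a_i\|Y_i\le(2^{-j}b)^{1/4}\bigg[\Big(\sum_{i\le k}Y_i^2\Big)^{1/2}+\Big(k\sum_{i>k}Y_i^4\Big)^{1/4}\bigg].$$
The right-hand side does not depend on $a$. By Lemma 8, we have $\mathbb EY_i^4\le25\|z_i\|^4/b$, and hence $\mathbb EY_i^2\le5\|z_i\|^2/\sqrt b$. Combining Jensen's inequality with (5), (6) and $k/R\le2^{j+2}s/N$ yields
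$$\mathbb E\Psi_j(z)\le\sqrt5\,\big(1+(1-4\alpha)^{-1/4}\big)\,2^{-j/4}\Lambda\Big(\frac kR\Big)^\alpha\le C_2\,2^{-(1/4-\alpha)j}\Lambda\Big(\frac sN\Big)^\alpha,\tag{7}$$
where $C_2$ depends only on $\alpha$.

**Step 3: A small net.** Put
$$\rho=2\sqrt{sb},\qquad m=\lceil s^{3/2}N^{-1/2}\rceil,\qquad\tau=\rho\sqrt{\frac{2\log(4N)}{mR}}.$$
Take $z=(U\otimes I_b)w\in\mathcal Z_j$. Since $\|w\|_1\le\sqrt{kb}\le\rho$, the vector $w$ is the mean of a random vector taking values in $\{\pm\rho e_1,\dots,\pm\rho e_N\}$, where the $e_n$ are the identity basis elements. The image of each such value under $U\otimes I_b$ has entries bounded by $\rho/\sqrt R$.

Average the images of $m$ independent copies. By Theorem 10, each entry of this average differs from the corresponding entry of $z$ by more than $\tau$ with probability at most
$$2\exp\Big(-\frac{m\tau^2R}{2\rho^2}\Big)=\frac1{2N}.$$
Thus some outcome lies within $\ell_\infty$ distance $\tau$ of $z$.

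There are at most $(2N)^m$ possible averages. For each one that lies within $\tau$ of $\mathcal Z_j$, select a point of $\mathcal Z_j$ within $\tau$ of it. This gives a set $\mathcal N\subseteq\mathcal Z_j$, independent of $B$, with $|\mathcal N|\le(2N)^m$, such that every $z\in\mathcal Z_j$ has some $z'\in\mathcal N$ with $\|z-z'\|_\infty\le2\tau$. Every $a\in\mathcal A_j$ satisfies $\|Ba\|_1\le\sqrt{kb}\le\rho$, and so
$$\Psi_j(z)\le\Psi_j(z')+2\rho\tau.\tag{8}$$

**Step 4: Concentration.** Fix $z'\in\mathcal N$. The blocks of each $a\in\mathcal A_j$ have norm at most $\sqrt{b/s}$, so changing $B_i$ changes $\Psi_j(z')$ by at most $c_i=2\sqrt{b/s}\,\|z_i'\|$. Here $\sum_ic_i^2\le4b/s$. With $t=\sqrt{6bm\log(2N)/s}$, Theorem 10 gives
$$\Pr\big[\Psi_j(z')>\mathbb E\Psi_j(z')+t\big]\le(2N)^{-3m}.$$
We take a union bound over $\mathcal N$ and over the at most $N\log_2(2b)$ pairs $(s,j)$. Since $m\geq1$, the total failure probability is at most $N\log_2(2b)(2N)^{-2}$, as claimed.

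Because $s^3\ge N$, we have $s^{3/2}N^{-1/2}\le m\le2s^{3/2}N^{-1/2}$. Substituting this and $R=N/b$ gives
$$2\rho\tau+t\le C_3\,b^{3/2}\sqrt{\log N}\,\Big(\frac sN\Big)^{1/4}$$
for an absolute constant $C_3$. Outside the failure event, (7) and (8) then imply
$$\sup_{z\in\mathcal Z_j}\Psi_j(z)\le\Big(C_2\,2^{-(1/4-\alpha)j}\Lambda+C_3b^{3/2}\sqrt{\log N}\Big)\Big(\frac sN\Big)^\alpha.$$
Now substitute into (4). The first terms form a convergent geometric series, and $b^{3/2}\log_2(2b)\le2b^2$. This proves the lemma. ∎

In words, the product enlarges the matrix by a factor of $b$, while multiplying $\Lambda$ by a constant independent of $b$ and adding a term polynomial in $b$. Balancing these two costs gives the main theorem.

*Proof of Theorem 2.* Put $\ell=\lceil\sqrt r\rceil$, $d=4^\ell$, $b=d^2$ and $T=\lfloor r/(2\ell)\rfloor$. Then $R_0=N/b^T$ is a power of 4 smaller than $b$. Start with the Kronecker power of $U_4$ of order $R_0$, which satisfies the hypothesis of Lemma 9 with $\Lambda_0=b$, and apply the lemma $T$ times. The failure probabilities sum to at most $\log_2(2b)/(2b)$. This is less than 1, and it tends to 0 as $r$ grows.

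The successive constants can be taken to satisfy $\Lambda_{t+1}=C_1(\Lambda_t+b^2\sqrt{\log N})$. By induction,
$$\Lambda_T\le(2C_1)^Tb^2\sqrt{\log N}.$$
Both $T$ and $\log b$ are $O(\sqrt{\log N})$, so Lemma 5 gives the first claim. Taking $\alpha=1/5$ gives the second. ∎

### 3.3 Consequences for strongly regular graphs

As observed in [18, Chapter 3], a real ETF can only break the bottleneck if its graph has small cliques and beats the expander mixing lemma on small vertex sets. Theorem 2 supplies such graphs. Let $E(\mathcal I,\mathcal J)$ count the ordered pairs of adjacent vertices in $\mathcal I\times\mathcal J$.

**Corollary 11.** *For each $\varepsilon>0$ and each sufficiently large $N=4^r$, there is a strongly regular graph with parameters $(N-1,\frac N2,\frac N4,\frac N4)$ such that*
$$\Big|E(\mathcal I,\mathcal J)-\tfrac12|\mathcal I||\mathcal J|\Big|\le N^{1/4+\varepsilon}K^{1/4}\big(|\mathcal I||\mathcal J|\big)^{1/2}$$
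*for every $K$ and all vertex sets with $|\mathcal I|,|\mathcal J|\le K$. Its clique and independence numbers are $O(N^{1/3+4\varepsilon/3})$.*

*Proof.* Take the flat reflection $V$ from the proof of Theorem 2, with $\alpha>\frac14-\frac\varepsilon2$. For large $N$, we have $\|V\|_{(K)}\le N^\varepsilon(K/N)^{1/4}$ for all $K$. Conjugate $H=\sqrt NV$ by a diagonal sign matrix so that its first row and column consist of ones. This changes neither the diagonal nor $\|\cdot\|_{(K)}$.

On the remaining $N-1$ indices, join $i$ to $j$ when $H[i,j]=-1$. Since the rows of $H$ are orthogonal, each vertex has $N/2$ neighbors, and any two vertices have $N/4$ common neighbors. The inequality follows from
$$\mathbf 1_{\mathcal I}^{\mathrm T}H\mathbf 1_{\mathcal J}=|\mathcal I||\mathcal J|-2E(\mathcal I,\mathcal J).$$
For a clique or an independent set of size $K$, it gives $K-2\le2N^{1/4+\varepsilon}K^{1/4}$, which proves the last claim. ∎

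## 4 Deterministic equiangular tight frames beyond the bottleneck

We now reverse the sizes in Lemma 7: the flat reflection $U$ is small, and the blocks are large. The bases $B_i$ consist of chirps. As in [6], we choose the chirp rates so that certain sums of reciprocals rarely coincide.

Throughout this section, $p$, $R$ and $N$ are as in Theorem 3, and $e(t)=\exp(2\pi\mathrm it/p)$ for $t\in\mathbb F_p$. We write $\lesssim$ for an inequality up to an absolute constant factor.

### 4.1 Chirps and the symplectic Fourier transform

Put $\Omega=\begin{bmatrix}0&1\\-1&0\end{bmatrix}$. For $t\in\mathbb F_p$, define matrices indexed by $\mathbb F_p^2$ by
$$F[\xi,\eta]=\frac1p\,e(\xi\cdot\Omega\eta),\qquad\Gamma_t[\xi,x]=\frac1p\,e\Big(\frac t2\,\xi\cdot\xi+x\cdot\xi\Big).$$
Both are unitary, and $F$ is self-adjoint because $\Omega$ is antisymmetric.

**Lemma 12.** *If $1+st\ne0$, then*
$$(\Gamma_s^*F\Gamma_t)[x,y]=\frac1p\,e\bigg(\frac{t\,x\cdot x+2\,x\cdot\Omega y-s\,y\cdot y}{2(1+st)}\bigg).$$

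*Proof.* The entry equals $p^{-3}\sum_{\zeta\in\mathbb F_p^4}e(\frac12\zeta\cdot A\zeta+v\cdot\zeta)$, where $v=(-x,y)$ and
$$A=\begin{bmatrix}-sI&\Omega\\\Omega^{\mathrm T}&tI\end{bmatrix},\qquad A^{-1}=\frac1{1+st}\begin{bmatrix}-tI&\Omega\\\Omega^{\mathrm T}&sI\end{bmatrix}.$$
Completing the square extracts the factor $e(-\frac12v\cdot A^{-1}v)$. What remains is a quadratic Gauss sum in four variables. Since $\det(A/2)=(1+st)^2/16$ is a nonzero square, this sum equals $p^2$. ∎

When $s=t$ and $x=y$, the entry is $1/p$. Hence the bases $B_i=\Gamma_{t_i}$ satisfy the hypotheses of Lemma 7 with $b=p^2$, provided $1+t_it_j\ne0$ for all $i,j$.

### 4.2 Choosing the chirp rates

**Lemma 13.** *For large $p\equiv3\bmod4$, one can find in deterministic polynomial time elements $t_1,\dots,t_R\in\mathbb F_p$ such that*

(i) *$1+t_it_j\ne0$ for all $i,j$, and*

(ii) *with $\lambda_{ij}=t_j/(1+t_it_j)$, for each $i$ and each $u\in\mathbb F_p$, at most $6\cdot600^3$ triples $(j_1,j_2,j_3)$ satisfy $\lambda_{ij_1}+\lambda_{ij_2}+\lambda_{ij_3}=u$.*

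*Proof.* Put $t_i=f(i)$, where $f$ is a uniformly random polynomial over $\mathbb F_p$ of degree at most 600. Any 601 of the $t_i$ are independent and uniform. Condition (i) holds for $i=j$ because $-1$ is not a square, so it fails with probability at most $R^2/p$.

Call an $h$-tuple of indices an *$(i,u)$-solution* if $\lambda_{ij_1}+\cdots+\lambda_{ij_h}$ is defined and equals $u$. Consider the event that, for some $i$, $u$ and $h\in\{1,2,3\}$, there are 200 such solutions that avoid the index $i$ and pairwise share no index. The map $t\mapsto t/(1+t_it)$ is injective on its domain, and $p>3$. So given $t_i$, a tuple avoiding $i$ is a solution with probability at most $1/p$, even if it has repeated entries. The event therefore has probability at most
$$3\cdot R\cdot p\cdot R^{600}\cdot p^{-200}\le3p^{-0.67}.$$
Thus some $f$ satisfies (i) and avoids this event.

For this $f$, let $g_h$ be the largest number of $h$-tuples that are $(i,u)$-solutions, over all $i$ and $u$. A maximal family of pairwise disjoint solutions avoiding $i$ covers, together with $i$, fewer than 600 indices. Every solution contains one of these indices. Removing that entry shows $g_h\le600h\,g_{h-1}$, where $g_0=1$. This gives (ii).

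There are $p^{601}$ choices of $f$, and both conditions can be checked in polynomial time, so exhaustive search finds one. ∎

We have not tried to make this search efficient. Let $U$ be the Kronecker power of $U_4$ of order $R$, and let $V$ be the flat reflection that Lemma 7 produces from $U$, $F$ and $B_i=\Gamma_{t_i}$. Then $H=\sqrt NV$ is given by
$$H[(i,x),(j,y)]=\sqrt R\,U[i,j]\;e\bigg(\frac{t_j\,x\cdot x+2\,x\cdot\Omega y-t_i\,y\cdot y}{2(1+t_it_j)}\bigg).\tag{9}$$
Lemma 5 turns this into the Gram matrix of an ETF. Cholesky factorization then yields the frame to any desired precision.

### 4.3 Flat restricted orthogonality

We need two known results. The first is a form of the flat RIP lemma of [6].

**Theorem 14** ([2]; [18, Chapter 3]). *Let $K\ge2$. Suppose $\Phi$ has unit-norm columns $\varphi_n$ such that*
$$\Big|\Big\langle\sum_{n\in\mathcal I}\varphi_n,\sum_{n\in\mathcal J}\varphi_n\Big\rangle\Big|\le\hat\theta\,(|\mathcal I||\mathcal J|)^{1/2}$$
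*for all disjoint $\mathcal I,\mathcal J$ of size at most $K$. Then $\delta_{2K}\lesssim\hat\theta\log K$.*

**Theorem 15** (Rudnev and Shkredov [20]; see also [15]). *Let $p\equiv3\bmod4$ be prime, and let $S$ be a subset of the paraboloid $\{(x\cdot x,x):x\in\mathbb F_p^2\}$ with $|S|\le p^{26/21}$. Then the number of solutions of $s_1+s_2=s_3+s_4$ in $S$ is $\lesssim|S|^{17/7}$.*

We convert this count into cancellation using Hölder's inequality, following the analysis of Bourgain's two-source extractor [5, 15].

**Lemma 16.** *Let $A\subseteq\mathbb F_p^2$ with $|A|\le p^{26/21}$, and let $\mathcal J$ be a set of indices with at most $L$ members in each block. Then for every $i$,*
$$\Big|\sum_{x\in A}\sum_{(j,y)\in\mathcal J}H[(i,x),(j,y)]\Big|^{12}\lesssim p^3|A|^{73/7}|\mathcal J|^9L^2.$$

*Proof.* Define points of $\mathbb F_p^3$ by
$$X(x)=(x\cdot x,\,x),\qquad Y(j,y)=\Big(\frac{\lambda_{ij}}2,\ \frac{\Omega y}{1+t_it_j}\Big).$$
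By (9), the inner sum has the form
$$G(x)=\sum_{(j,y)\in\mathcal J}c_{j,y}\,e\big(X(x)\cdot Y(j,y)\big)$$
with $|c_{j,y}|=1$. Choose unimodular $d_x$ such that $d_xG(x)^3=|G(x)|^3$, and put $D(\zeta)=\sum_{x\in A}d_x\,e(X(x)\cdot\zeta)$. Orthogonality of characters and Theorem 15 give
$$\sum_{\zeta\in\mathbb F_p^3}|D(\zeta)|^4\lesssim p^3|A|^{17/7}.$$

Let $\nu(\zeta)$ count the triples in $\mathcal J^3$ whose images under $Y$ sum to $\zeta$. Then $\|\nu\|_1=|\mathcal J|^3$. By Lemma 13, the first coordinate of $\zeta$ leaves boundedly many choices for $(j_1,j_2,j_3)$. For each of these, $y_1$ and $y_2$ determine $y_3$. Hence $\|\nu\|_\infty\lesssim L^2$. Applying Hölder's inequality twice,
$$\Big(\sum_{x\in A}|G(x)|\Big)^3\le|A|^2\sum_{x\in A}d_xG(x)^3\le|A|^2\sum_\zeta\nu(\zeta)|D(\zeta)|\le|A|^2\|\nu\|_1^{3/4}\|\nu\|_\infty^{1/4}\|D\|_4.$$
Raising to the fourth power gives the result. ∎

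Lemma 16 is effective for sets that meet many blocks, and (2) is effective for sets that meet few. Together they cover every case.

*Proof of Theorem 3.* The construction runs in polynomial time by Lemma 13. Put $K=\lfloor N^{0.503}\rfloor$. Since $N\le p^{2.33}$, we have $K\le p^{26/21}$.

Call a set of indices *regular* if the sizes of its nonempty intersections with the blocks differ by a factor of at most 2. Let $\mathcal I$ and $\mathcal J$ be nonempty regular sets of size at most $K$, meeting $k'$ and $k$ blocks, respectively, and put
$$\theta=\frac{|\mathbf 1_{\mathcal I}^*V\mathbf 1_{\mathcal J}|}{(|\mathcal I||\mathcal J|)^{1/2}}.$$
Since $V$ is self-adjoint, we may assume $k'\le k$. By (1) and (2),
$$\theta\le k/\sqrt R.\tag{10}$$

Next, apply Lemma 16 to each of the $k'$ blocks of $\mathcal I$, with $|A|\le2|\mathcal I|/k'$ and $L=2|\mathcal J|/k$. The triangle inequality gives
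$$|\mathbf 1_{\mathcal I}^*H\mathbf 1_{\mathcal J}|^{12}\lesssim p^3\,(k')^{11/7}|\mathcal I|^{73/7}\,|\mathcal J|^{11}k^{-2}.$$
Dividing by $N^6|\mathcal I|^6|\mathcal J|^6$ and using $k'\le k$, we get
$$\theta^{12}\lesssim p^3K^{66/7}N^{-6}k^{-3/7}.$$
Multiply this by the $\frac37$ power of (10) to eliminate $k$. Since $R\asymp p^{0.33}$ and $N\asymp p^{2.33}$, we obtain
$$\theta^{87/7}\lesssim p^3K^{66/7}N^{-6}R^{-3/14}\lesssim p^{\beta},$$
where
$$\beta=3+\tfrac{66}7(0.503)(2.33)-6(2.33)-\tfrac3{14}(0.33)<-0.0005.$$
Thus $\theta\lesssim p^{-c_0}$ with $c_0=4\cdot10^{-5}$.

Every set of indices splits into $O(\log p)$ regular sets, by grouping its blocks dyadically according to size. By the Cauchy–Schwarz inequality, all sets $\mathcal I,\mathcal J$ of size at most $K$ therefore satisfy
$$|\mathbf 1_{\mathcal I}^*V\mathbf 1_{\mathcal J}|\lesssim p^{-c_0}(\log p)\,(|\mathcal I||\mathcal J|)^{1/2}.$$
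Off the diagonal, the Gram matrix in Lemma 5 equals $-V/(1-N^{-1/2})$. Theorem 14 then gives $\delta_{2K}\lesssim p^{-c_0}\log^2p$, which is at most $N^{-c}$ for $c=10^{-5}$ and large $p$. ∎

Theorem 2 has the optimal exponent but uses randomness, while Theorem 3 is deterministic but complex and far from optimal. We close with the problem of obtaining the best features of both.

**Problem 17.** Give a deterministic construction of real equiangular tight frames with $N\ge2M$ that are $(K,\delta)$-RIP for some $\delta<\sqrt2-1$ and $K=M^{1-o(1)}$.
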